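# Formal Ueda linearizations converge in compact Kähler manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $D$ be an effective divisor on a compact Kähler manifold. We prove that if $\mathcal O(D)$ is unitary flat on the formal neighborhood of $D$, then it is unitary flat on an actual neighborhood. No arithmetic condition is imposed, and $D$ may be singular and non-reduced. It follows that Ueda's class $(\gamma)$ does not occur in any compact complex surface. We also show that the statement fails in every codimension $r\ge2$, but holds for complete intersections of members of one linear system with non-torsion normal bundle. This answers a question of Koike on blow-ups of del Pezzo manifolds.

## 1. Introduction

A *flat bundle* means a Hermitian line bundle with a flat unitary connection. We also regard it as a holomorphic line bundle. A line bundle is *semipositive* if it has a smooth Hermitian metric with semipositive curvature.

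Let $D\neq0$ be an effective divisor with compact support $Y$ in a complex manifold $X$ of dimension $m\ge2$. Put $\widehat{\mathcal O}=\varprojlim\mathcal O_X/\mathcal O_X(-kD)$.

We call $D$ **flat** if near $Y$ it is the divisor of a holomorphic section $w$ of a flat bundle $L$. Equivalently, $D$ has local equations $w_j$ with
$$w_j=t_{jk}w_k,\qquad t_{jk}\in U(1)\ \text{locally constant}.$$
We call $D$ **formally flat** if the same holds for local generators $w_j$ of $\widehat{\mathcal O}(-D)$. The pair $(L,w)$ is then a *formal linearization*.

Suppose $D=Y$ is smooth with flat normal bundle $N$. Ueda [U] defined obstruction classes $u_n\in H^1(Y,N^{-n})$, $n\geq1$. They all vanish exactly when $Y$ is formally flat, and $Y$ is then of *infinite type*. He divided curves of self-intersection zero into three classes:

- $(\alpha)$: finite type;
- $(\beta)$: flat;
- $(\gamma)$: infinite type but not flat.

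### Known results

Ueda proved that infinite type implies flatness when $N$ is torsion or Diophantine [U, Theorem 3], extending work of Arnol'd [A]. Ogawa weakened the hypothesis to a Brjuno condition (see [CFSTZ, §1.1]). There are versions in higher codimension, by Koike [K1] and Gong–Stolovitch [GS], and for singular reduced curves, by Koike [K4]. All of these need arithmetic hypotheses.

Some hypothesis is necessary, because Ueda constructed curves of class $(\gamma)$ in non-compact surfaces [U, §5.4]. Whether class $(\gamma)$ occurs in a *compact* surface is a well-known open problem; see [CLPT, p. 1464], [K3, p. 242] and [CFSTZ, §1.3].

The best result so far is due to Chen, Filip, Sun, Tosatti and Zhang [CFSTZ]. They proved that a smooth anticanonical curve of self-intersection zero is flat, even in a non-compact surface. This settled the question of Demailly–Peternell–Schneider on nine-point blow-ups of $\mathbb P^2$. They deduced that class $(\gamma)$ does not occur for curves of genus one in compact surfaces.

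### New results

**Theorem A.** *Every formally flat effective divisor $D$ on a compact Kähler manifold is flat, and $\mathcal O(D)$ is semipositive. If the support is connected and $(L,w)$ is a formal linearization with $L$ of infinite order, then $w$ itself converges.*

**Corollary B.** *Let $Y$ be a smooth connected curve with $Y^2=0$ in a compact complex surface $X$.*

1. *$Y$ is not of class $(\gamma)$.*
2. *$X\setminus Y$ is Stein if and only if $Y$ has finite type and $X\setminus Y$ contains no compact curve.*

Part 2 settles the Steinness question of [H, Problem VI.3.4] and [CFSTZ, §1.3] for smooth curves of self-intersection zero. In all dimensions we obtain the following dichotomy.

**Theorem C.** *Let $Y$ be a smooth connected hypersurface with flat normal bundle in a compact Kähler manifold. The following are equivalent.*

1. *$Y$ is of infinite type.*
2. *$Y$ is flat.*
3. *$\mathcal O(Y)$ is semipositive.*
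4. *The class $c_1(\mathcal O(Y))$ contains a closed positive current other than $[Y]$.*

The equivalence of 2 and 3 is due to Koike [K2]. For surfaces, $4\Rightarrow1$ follows from [U, Theorem 2]. Our proof uses neither result.

Now let $Y$ be a submanifold of codimension $r$ with unitary flat normal bundle. Call $Y$ *flat* if it has local defining systems $w_j=(w_j^1,\dots,w_j^r)$ with constant unitary transition matrices. It is of infinite type in the sense of [K1, §3] exactly when such systems exist formally.

**Theorem D.** *Let $\mathcal H$ be a line bundle on a compact Kähler manifold $X$. Suppose $r$ members of $|\mathcal H|$ meet transversally, with connected intersection $Y$ of positive dimension. Assume that $\mathcal H|_Y$ is flat of infinite order and that $Y$ is of infinite type. (The last condition is automatic if $Y$ is a torus.) Then $Y$ is flat, $\mathcal H$ is flat near $Y$, and $\mathcal H$ is semipositive.*

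**Corollary E.** *Let $V$ be a projective manifold of dimension $m\geq 2$ with $-K_V=(m-1)A$ and $A$ ample. Let $E$ be a curve cut out transversally by $m-1$ members of $|A|$. Let $X$ be the blow-up of $V$ at any $(A^m)$ distinct points of $E$. Then $-K_X$ is semipositive and the strict transform of $E$ is flat.*

This removes the arithmetic hypotheses from [K1, Corollaries 1.2 and 1.3]. It answers [K1, Question 7.3]: there are no exceptional points. It applies, for example, to $\mathbb P^3$ blown up at any eight distinct points of a smooth intersection of two quadrics.

**Proposition F.** *For every $r\ge2$ there is an elliptic curve of codimension $r$ in a projective manifold that has unitary flat normal bundle and infinite type, but is not flat.*

### Method

The classical approach solves a $\bar\partial$-equation in $L^{-n}$ at order $n$, and loses a factor $1/\operatorname{dist}(L^n,1)$. We show instead that the constant term of the Laurent expansion of $w^{-n}$ along $D$ is bounded by its polar part, *uniformly in $n$* (§3). A generating function of Faber type turns this linear estimate into convergence (§4). Whenever the hypotheses of the estimate fail, Hodge theory gives flatness directly (§2).

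The idea that a logarithmic volume form can compensate for small divisors appears in [CFSTZ]. Here that role is played by all of $H^{m-2}(X,K_X(D))$, deformed along $\operatorname{Pic}^0(X)$.

## 2. Reductions and the Hodge-theoretic case

In §§2–4, $(X,\omega)$ is a connected compact Kähler manifold and $(L,w)$ is a formal linearization of $D=\sum\mu_i\Gamma_i$. We first deal with semipositivity, by a standard gluing [B].

**Lemma 2.1.** *Let $s_1,\dots,s_r$ be sections of a line bundle $\mathcal H$ on a compact manifold. If $\mathcal H$ is flat near their common zero set, then $\mathcal H$ is semipositive.*

*Proof.* Let $\varphi_0$ be the weight of the flat metric and let $\varphi_1=\log\sum|s_\lambda|^2$. For large $c$, consider the regularized maximum of $\varphi_0-c$ and $\varphi_1$. It equals $\varphi_0-c$ near the zero set, and equals $\varphi_1$ near the boundary of a fixed small neighborhood. Extend it by $\varphi_1$. ∎

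To prove the rest of Theorem A we may assume that **$Y$ is connected and $\gcd(\mu_i)=1$**. Indeed, the connected components can be treated separately. If $D=dD_0$, local $d$-th roots of the $w_j$ form a formal linearization of $D_0$, and the assertions for $D_0$ imply those for $D$.

By triangulability, there is an open neighborhood $U$ of $Y$ that deformation retracts onto $Y$. Flat bundles on $U$ are classified by the compact Lie group $\operatorname{Hom}(H_1(Y,\mathbb Z),U(1))$. We regard $L$ as one of them.

For divisors $Z,Z'$ put $Z\cdot Z'=\int_Xc_1(Z)c_1(Z')\omega^{m-2}$. Since $\mathcal O(D)|_Y$ is flat, $D\cdot\Gamma_i=0$ for all $i$. So for $Z=\sum q_i\mu_i\Gamma_i$ with $q_i\in\mathbb Q$ we have
$$Z\cdot Z=-\sum_{i<j}(q_i-q_j)^2\mu_i\mu_j\,\Gamma_i\cdot\Gamma_j .$$
For $i\ne j$ the number $\Gamma_i\cdot\Gamma_j$ is non-negative, and it is positive when the two components meet. This gives Zariski's lemma:
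$$Z\text{ a divisor supported on }Y,\quad Z\cdot Z\ge0\quad\Longrightarrow\quad Z\in\mathbb ZD.\tag{2.1}$$

**Lemma 2.2.** *Let $M$ be a flat bundle on $U$.*

(a) *$H^0(D,M)=0$ unless $M$ is trivial as a flat bundle, and $H^0(D,\mathcal O_D)=\mathbb C$.*

(b) *Suppose $M$ has a holomorphic section $h\not\equiv0$ on a connected neighborhood of $Y$, with $h|_Y=0$. Then $D$ is flat.*

*Proof.* (a) We follow Ramanujam's argument. Let $s\neq0$ be a section. Let $Z$ be the largest divisor with $0\le Z\le D$ on which $s$ vanishes, so $Z\ne D$. On each component $\Gamma$ of $D-Z$, $s$ induces a nonzero section of $M(-Z)|_\Gamma$. Hence $Z\cdot\Gamma\le0$, and
$$Z\cdot Z=-Z\cdot(D-Z)\ge0.$$
By (2.1), $Z=0$. Thus restriction of sections to the reduced space $Y$ is injective.

On $Y$, a section has constant modulus by the maximum principle. It is therefore locally constant in flat frames. This proves (a).

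(b) Write $\operatorname{div}h=Z+Z'$, where $Z>0$ is supported on $Y$ and $Z'\geq 0$ contains no $\Gamma_i$. Let $b_i\ge0$ be the degree of $Z'|_{\Gamma_i}$ with respect to $\omega$. Since $M$ is flat, $Z\cdot\Gamma_i+b_i=0$. Therefore $\sum\mu_ib_i=-Z\cdot D=0$, and all $b_i$ vanish.

So $Z'$ misses $Y$ and $Z\cdot Z=0$. By (2.1), $Z=kD$ with $k\ge1$. Local $k$-th roots of $h$ show that $D$ is flat. ∎

**Lemma 2.3.** *Let $(L',w')$ be another formal linearization. Then $L'\cong L$ as flat bundles. If $L$ has infinite order, then $w'$ is a constant multiple of $w$.*

*Proof.* The quotient $w'/w$ is an invertible formal section of $L'\otimes L^{-1}$. By Lemma 2.2(a) this bundle is trivial, and $w'/w-c\in\widehat{\mathcal O}(-D)$ for some constant $c$.

Suppose $w'/w-c\in\widehat{\mathcal O}(-kD)$ with $k\ge1$. Dividing by $w^k$ gives a formal section of $L^{-k}$. If $L$ has infinite order, this section vanishes on $D$ by Lemma 2.2(a). By induction $w'/w=c$. ∎

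The next argument is modelled on the treatment of torsion normal bundles in [N] and [CLPT].

**Proposition 2.4.** *Suppose $D$ is not flat. Then $H^1(X,\mathcal O(-D))=0$, and for no $n\ge1$ is $L^{-n}$ the restriction of a flat bundle on $X$.*

*Proof.* We claim that $H^1(X,F)\to H^1(D,F)$ is injective for every flat bundle $F$ on $X$.

By Hodge theory, a nonzero class is represented by $\bar\beta$, where $\beta\ne0$ is a closed holomorphic $1$-form with values in $F^{-1}$. Write $\beta=d\phi_j$ on small balls. Up to sign, the class is that of the Čech cocycle $\bar\phi_j-\bar\phi_k$. Suppose it vanishes on $D$. Then
$$\bar\phi_j-\bar\phi_k=\psi_j-\psi_k\quad\text{on }Y,$$
with $\psi_j$ holomorphic. So $u=\bar\phi_j-\psi_j$ is a global section of $F|_Y$.

The function $|u|^2=|\phi_j|^2+|\psi_j|^2-2\operatorname{Re}(\phi_j\psi_j)$ is plurisubharmonic on $Y$, hence constant. Applying $i\partial\bar\partial$ on $Y_{\rm reg}$ shows that $\phi_j$ is locally constant on $Y$. The local primitives of $\beta$ that vanish on $Y$ therefore glue to a nonzero section of $F^{-1}$ near $Y$. By Lemma 2.2(b), $D$ is flat. This contradiction proves the claim.

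Taking $F=\mathcal O$ and using $H^0(D,\mathcal O_D)=\mathbb C$, we get $H^1(X,\mathcal O(-D))=0$.

Now suppose $F|_U\cong L^{-n}$. The polar part of $w^{-n}$ is a section of $F(nD)/F$. Let $\xi\in H^1(X,F)$ be its coboundary. The polar part lifts to the section $w^{-n}$ of $F(nD)/F(-D)$, so $\xi|_D=0$. By the claim, $\xi=0$.

Thus $F$ has a global meromorphic section $\sigma$ with the same polar part as $w^{-n}$. Near $Y$, $1/\sigma$ is a holomorphic section of $L^n$ with divisor $nD$. Lemma 2.2(b) again gives a contradiction. ∎

## 3. The constant term is bounded by the polar part

### Charts

Choose finitely many coordinate polydiscs $V_j=B_j\times\Delta\Subset U$, with coordinates $(z,x)$ defined near $\overline{V_j}$ and $\Delta=\{|x|<1\}$. Choose open sets $V_j'\Subset V_j$ that cover $Y$. Taking the charts small, we arrange the following near $\overline{V_j}$.

- $D$ is defined by a monic polynomial $W_j(z,x)$ in $x$ of degree $d_j\geq 1$, all of whose roots satisfy $|x|<1/2$.
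- $L$ has a holomorphic section $f_j$ with divisor $D$ and $f_j\equiv w \pmod{\widehat{\mathcal O}(-2D)}$.

Choose $\rho_j\in C_c^\infty(V_j')$ with $\sum\rho_j=1$ on an open neighborhood $U_0$ of $Y$. Choose a real function $\tau\in C_c^\infty(U_0)$ equal to $1$ near $Y$.

Fix $0<\varepsilon<1/2$. For $z\in B_j$, let $G_{j,z}$ be the union of the open $\varepsilon$-discs centered at the roots of $W_j(z,\cdot)$. A *cell* of $V_j$ is a set $\{z\}\times Q$, where $Q$ is a connected component of $G_{j,z}$. Its *boundary* is $\{z\}\times\partial Q$.

A cell meets $Y$, has diameter $O(\varepsilon)$, and has closure in $V_j$. We take $\varepsilon$ so small that:

- the closure of every cell lies in some $V_k'$;
- if a cell meets $V_k'$, then its closure lies in $V_k$.

At every point of $V_j$ outside its cells, including the boundary points of cells, we have $|W_j|\ge\varepsilon^{d_j}$. So we can fix an open neighborhood $U_1$ of $Y$ that contains no such point for any $j$, and on which $\tau=1$.

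Let $M$ be a flat bundle on $U$. By Weierstrass division, a section of $M|_D$ over $V_j$ has a unique holomorphic representative that is, in a flat frame, a polynomial in $x$ of degree $<d_j$. We call it the *normal representative*. It is given by Hermite's formula (compare [K4]):
$$\frac1{2\pi i}\int_{\partial G_{j,z}}\tilde c(z,\zeta)\,\frac{W_j(z,\zeta)-W_j(z,x)}{(\zeta-x)\,W_j(z,\zeta)}\,d\zeta .\tag{3.1}$$
On each cell, $\tilde c$ may be any holomorphic representative defined near the closure of that cell. Indeed, adding a multiple of $W_j$ does not change the residues.

### The estimate

A *datum* consists of:

- a flat bundle $M$ on $U$ and an integer $n\geq 0$;
- a global section $s$ of $M(nD)/M(-D)$;
- sections $P_j\in H^0(V_j,M(nD))$ with the same polar part as $s$.

Then $s-P_j$ is a section of $M|_D$ over $V_j$. Let $c_j$ be its normal representative, and put
$$\|P\|=\max_j\sup_{V_j\setminus U_1}|P_j|,\qquad\|c\|=\max_j\sup_{V_j}|c_j|.$$

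**Proposition 3.1.** *Assume $H^1(X,\mathcal O(-D))=0$. There is a constant $C>0$ such that*
$$\|c\|\le C\|P\|$$
*for every datum in which $M$ is not the restriction of a flat bundle on $X$. In particular, $C$ is independent of $M$ and $n$.*

*Proof.* Put $S_j=P_j+c_j$. On $V_j\cap V_k$, the difference $P_j-P_k$ is holomorphic, and $S_j-S_k$ is a holomorphic section of $M(-D)$.

**Step 1: two local estimates.** First,
$$|P_j-P_k|\le2\|P\|\quad\text{on }V_j\cap V_k'.\tag{3.2}$$
Outside the cells of $V_j$ this is immediate. On a cell that meets $V_k'$ it follows from the maximum principle on that cell.

Second, there is a constant $C_0$, independent of the datum, such that
$$\|c\|\le C_0\Big(\|P\|+\max_k\sup_{V_k'}|c_k|\Big).\tag{3.3}$$
To see this, apply (3.1). On a cell of $V_j$ with closure in $V_k'$, use the representative $\tilde c=c_k+P_k-P_j$. The contour lies outside $U_1$, has length at most $2\pi d_j\varepsilon$, and satisfies $|W_j|\ge\varepsilon^{d_j}$. This gives (3.3). In particular, $\|c\|$ is finite whenever $\|P\|$ is.

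**Step 2: compactness.** As in [KS], we argue by contradiction. Suppose there are data with non-extendable bundles $M_\nu$ such that $\|c^\nu\|=1$ and $\|P^\nu\|\to0$. We pass to subsequences freely. We may assume that $M_\nu\to M_\infty$.

Choose a space $\mathcal A$ of closed real $1$-forms on $X$ that maps isomorphically onto the image of $H^1(X,\mathbb R)\to H^1(U,\mathbb R)$. Choose a space $\mathcal B$ of closed real $1$-forms on $U$ that maps isomorphically onto a complement of this image. Both spaces are finite-dimensional.

For large $\nu$ we identify $M_\nu$ with the Hermitian bundle $M_\infty$, with its connection changed by $i\alpha_\nu$, where
$$\alpha_\nu=a_\nu+\theta_\nu,\qquad a_\nu\in\mathcal A,\quad\theta_\nu\in\mathcal B,\quad a_\nu\to0,\quad\theta_\nu\to0.$$
On $V_j$ write $\alpha_\nu=d\phi_{\nu j}$, with $\phi_{\nu j}$ real and tending to $0$ uniformly. Multiplication by $e^{i\phi_{\nu j}}$ takes holomorphic sections of $M_\nu$ to holomorphic sections of $M_\infty$.

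By Montel's theorem, $c_j^\nu$ converges locally uniformly on $V_j$ to a holomorphic section $c_j^\infty$ of $M_\infty$. The limit is a polynomial in $x$ of degree $<d_j$. By (3.3), the $c_j^\infty$ are not all zero.

Divisibility by $W_j$ is preserved under locally uniform limits. So by (3.2), the $c_j^\infty$ are the normal representatives of a nonzero global section of $M_\infty|_D$. By Lemma 2.2(a), $M_\infty$ is trivial and every $c_j^\infty$ equals the same constant $\lambda\ne0$.

Since $M_\nu$ does not extend to $X$, it follows that $\theta_\nu\ne0$. Fix a norm on $\mathcal B$. We may assume that
$$\theta_\nu/|\theta_\nu|\to\theta\in\mathcal B\setminus\{0\}.$$

By (3.2), $S_j^\nu-S_k^\nu\to0$ locally uniformly on $V_j\cap V_k'$. The same holds for $(S_j^\nu-S_k^\nu)/W_k$. This is because multiplication by $W_k$ is injective with closed range on the Fréchet space of holomorphic functions.

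On $U_0\setminus Y$ put
$$\sigma_\nu=\sum_j\rho_jS_j^\nu,\qquad\eta_\nu=(\bar\partial+i\alpha_\nu^{0,1})\sigma_\nu .$$
On $U_0\cap V_k'$ we have $\eta_\nu=\sum_j(S_j^\nu-S_k^\nu)\bar\partial\rho_j$. Therefore $\eta_\nu/W_k$ is smooth across $Y$, and
$$\eta_\nu/W_k\to0\ \text{ locally uniformly on }U_0\cap V_k',\qquad\sigma_\nu\to\lambda\ \text{ uniformly on }\operatorname{supp}d\tau.\tag{3.4}$$

**Step 3: test forms.** Let $\Omega$ be any smooth $\bar\partial$-closed $(m,m-2)$-form on $X$ with values in $\mathcal O(D)$. We construct smooth $\mathcal O(D)$-valued $(m,m-2)$-forms $\Omega_\nu$, converging uniformly to $\Omega$, such that
$$\bar\partial_\nu\Omega_\nu=0,\qquad\text{where }\ \bar\partial_\nu=\bar\partial-ia_\nu^{0,1}\wedge.$$
Note that $\bar\partial_\nu^2=0$, since $a_\nu$ is closed.

By Serre duality and our hypothesis, $H^{m-1}(X,K_X(D))=0$. So the $\bar\partial$-Laplacian on $\mathcal O(D)$-valued $(m,m-1)$-forms is invertible, for any fixed smooth metric on $\mathcal O(D)$.

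The Laplacian $\Box_\nu$ of $\bar\partial_\nu$ differs from it by a first-order operator whose coefficients tend to $0$ in $C^\infty$. Hence, for large $\nu$, $\Box_\nu$ has a uniformly bounded inverse between Sobolev spaces of any fixed high order.

The form $\xi_\nu=\bar\partial_\nu\Omega$ is $\bar\partial_\nu$-closed and tends to $0$ in $C^\infty$. The Hodge decomposition gives $\xi_\nu=\bar\partial_\nu\bar\partial_\nu^*\Box_\nu^{-1}\xi_\nu$. So we may take
$$\Omega_\nu=\Omega-\bar\partial_\nu^*\Box_\nu^{-1}\xi_\nu.$$

**Step 4: the small divisor cancels.** Regard $\Omega_\nu$ as an ordinary form on $X\setminus Y$ such that each $W_k\Omega_\nu$ is smooth. Its holomorphic degree is $m$, so $d\Omega_\nu=ia_\nu\wedge\Omega_\nu$. On $U_0\setminus Y$ we obtain
$$\psi_\nu:=\eta_\nu\wedge\Omega_\nu=d(\sigma_\nu\Omega_\nu)+i\theta_\nu\wedge\sigma_\nu\Omega_\nu.\tag{3.5}$$
By (3.4), $\psi_\nu$ is smooth on all of $U_0$ and tends to $0$ uniformly on $\operatorname{supp}\tau$.

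Since $\theta_\nu$ is closed, (3.5) gives $d\psi_\nu=-i\theta_\nu\wedge\psi_\nu$. By continuity this holds on all of $U_0$. Stokes' theorem yields
$$\int d\tau\wedge\psi_\nu=i\int\tau\,\theta_\nu\wedge\psi_\nu .$$
On the other hand, $d\tau$ has compact support in $U_0\setminus Y$. So (3.5) and Stokes' theorem yield
$$\int d\tau\wedge\psi_\nu=i\int\sigma_\nu\,d\tau\wedge\theta_\nu\wedge\Omega_\nu .$$
The two right-hand sides are equal, and *each contains the factor $\theta_\nu$*. Divide by $|\theta_\nu|$ and let $\nu\to\infty$. Since $\lambda\ne0$, we get
$$\int_Xd\tau\wedge\theta\wedge\Omega=0\qquad\text{for every }\Omega\text{ as in Step 3}.\tag{3.6}$$

**Step 5: the class of $\theta$ extends to $X$.** The form $\bar\partial(\tau\theta^{0,1})=\bar\partial\tau\wedge\theta^{0,1}$ vanishes near $Y$. It therefore defines a class in $H^2(X,\mathcal O(-D))$. By (3.6) and Serre duality, this class is zero.

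So $\bar\partial(\tau\theta^{0,1})=\bar\partial\gamma$, where $\gamma$ is a $(0,1)$-form on $X$ that is locally a smooth form times an equation of $D$. Since $X$ is Kähler, we can write
$$\tau\theta^{0,1}-\gamma=a^{0,1}+\bar\partial u,$$
with $a$ a closed real $1$-form on $X$ and $u$ a smooth function on $X$.

Near a point of $Y$, write $\theta-a=d\phi$ with $\phi$ real, and write $\gamma=W_k\gamma'$. Then $\bar\partial(\phi-u)=W_k\gamma'$. Hence $\gamma'$ is $\bar\partial$-closed, and locally $\gamma'=\bar\partial v$. The function $h=\phi-u-W_kv$ is holomorphic.

On $Y$ we have $\operatorname{Im}u=-\operatorname{Im}h$. By the maximum principle, the global function $\operatorname{Im}u$ is constant on $Y$. So $h$ is locally constant on $Y$, and therefore so is $\phi-\operatorname{Re}u$.

Thus the closed form $\theta-a-d\operatorname{Re}u$ has local primitives that are constant on $Y$. Its class vanishes in $H^1(Y,\mathbb R)=H^1(U,\mathbb R)$. So $[\theta]$ lies in the image of $H^1(X,\mathbb R)$, which contradicts $\theta\in\mathcal B\setminus\{0\}$. ∎

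## 4. Proof of Theorem A

Suppose $D$ is not flat. By Proposition 2.4, Proposition 3.1 applies to $M=L^{-n}$ for every $n\ge1$. We will show that $w$ converges, which is a contradiction.

Define polynomials $\mathsf P_n$ by
$$-\log\big(1-ty\,e^{g(t)}\big)=\sum_{n\ge1}\mathsf P_n(y,g_1,\dots,g_{n-1})\,t^n,\qquad g(t)=\sum_{n\ge1}g_nt^n.$$
They have non-negative coefficients. If $y$ has weight $1$ and $g_k$ has weight $k$, then $\mathsf P_n$ is homogeneous of weight $n$.

**The recursion.** We construct sections $g_{n,j}\in H^0(V_j,L^{-n})$ inductively. Put
$$P_{n,j}=\mathsf P_n(f_j^{-1},g_{1,j},\dots,g_{n-1,j})\in H^0(V_j,L^{-n}(nD)).$$
We require that
$$P_{n,j}+g_{n,j}\equiv\frac{w^{-n}}n\pmod{\widehat{\mathcal O}(-D)}.\tag{4.1}$$

Fix $j$, drop it from the notation, and work in a flat unit frame. The ring $R=\Gamma(V_j\cap Y,\widehat{\mathcal O})$ is $f$-adically complete, and $f$ is not a zero divisor in it. For any choice of the $g_n$, put
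$$\Phi(t)=\sum_{n\ge1}\Phi_nt^n,\qquad\Phi_n=P_n+g_n-\frac{w^{-n}}n\in R[1/f].$$
Then $\Phi=-\log(1-te^g/f)+g+\log(1-t/w)$, so
$$e^{\Phi}\Big(e^{-g}-\frac tf\Big)=1-\frac tw.\tag{4.2}$$

Suppose $g_1,\dots,g_{n-1}$ have been chosen so that $\Phi_k\in fR$ for $k<n$. Temporarily set the remaining $g_k$ equal to zero. Write $e^\Phi=\sum e_kt^k$. Then $e_0=1$, $e_k\in fR$ for $1\le k<n$, and $e_n-\Phi_n\in R$.

Compare coefficients of $t^n$ in (4.2). Modulo $R$, we find
$$e_n\equiv\frac{e_{n-1}}f\equiv0\quad\text{if }n\ge2,\qquad e_1\equiv\frac1f-\frac1w\equiv0\quad\text{if }n=1.$$
The last congruence uses $f\equiv w \pmod{f^2}$. Hence $\Phi_n\in R$. In other words, $P_{n,j}$ and $w^{-n}/n$ have the same polar part.

So $(L^{-n},\,w^{-n}/n,\,(P_{n,j})_j)$ is a datum. We let $g_{n,j}$ be its normal representatives $c_j$. Then (4.1) holds, and the induction continues.

**The majorant.** Choose $\delta>0$ with $|f_j|\ge\delta$ on $V_j\setminus U_1$ for all $j$. Put $\|g_n\|=\max_j\sup_{V_j}|g_{n,j}|$. Proposition 3.1 gives
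$$\|g_n\|\le C\,\mathsf P_n(\delta^{-1},\|g_1\|,\dots,\|g_{n-1}\|).$$
By the implicit function theorem, the equation
$$b=-C\log\big(1-te^b/\delta\big)$$
has a holomorphic solution $b(t)=\sum_{n\ge1}b_nt^n$ near $t=0$. Its coefficients satisfy $b_n=C\,\mathsf P_n(\delta^{-1},b_1,\dots,b_{n-1})$.

By induction, $\|g_n\|\le b_n$. Hence $g(p,t)=\sum_n g_{n,j}(p)t^n$ is holomorphic on $V_j\times\{|t|<t_0\}$ for some $t_0>0$.

**Convergence of $w$.** Multiplying (4.2) by $f$ gives an identity in $R[[t]]$:
$$e^{\Phi(t)}\big(fe^{-g(t)}-t\big)=\frac fw\,(w-t).$$
Since $w\in fR$, we may substitute $t=w$. As $e^{\Phi(w)}$ is a unit, we obtain
$$w=f\,e^{-g(w)}.\tag{4.3}$$

The map $v\mapsto fe^{-g(v)}$ is an $f$-adic contraction of $fR$. So (4.3) has only one solution in $fR$. By the implicit function theorem, it has a holomorphic solution near $V_j\cap Y$ that vanishes on $Y$, and this solution is divisible by $f$. Hence $w$ converges, which is the desired contradiction.

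So $D$ is flat. Lemma 2.1 gives semipositivity, and Lemma 2.3 gives the last assertion of the theorem. ∎

## 5. Smooth hypersurfaces

### Proof of Corollary B

(1) Let $g$ be the genus of $Y$. If $g\ge2$, adjunction gives
$$(K_X+nY)^2=K_X^2+2n(2g-2)>0$$
for large $n$. So $X$ is projective [BHPV, Theorem IV.6.2], and Theorem A applies.

If $g=0$, the normal bundle is trivial and [U, Theorem 3] applies. The case $g=1$ is [CFSTZ, Theorem 1.6]. For Kähler $X$, both of these cases also follow from Theorem A.

(2) If $Y$ has infinite type, it is flat by (1). Then $\{|w|=\epsilon\}$ is a compact Levi-flat hypersurface in $X\setminus Y$ for small $\epsilon$. By the maximum principle along its leaves, $X\setminus Y$ carries no strictly plurisubharmonic function. So it is not Stein.

If $Y$ has finite type, [U, Theorem 1] gives a strictly plurisubharmonic function on a punctured neighborhood of $Y$ that tends to $+\infty$ along $Y$. By Grauert's solution of the Levi problem, $X\setminus Y$ is then Stein exactly when it contains no compact curve. ∎

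### Proof of Theorem C

Theorem A gives $1\Rightarrow2$, Lemma 2.1 gives $2\Rightarrow3$, and $3\Rightarrow4$ is clear. We prove $4\Rightarrow1$.

**Currents concentrating on $Y$.** Take a current as in 4. Using Siu's decomposition, remove its component along $Y$ and rescale. We obtain a closed positive current $T$ in the class of $Y$ with no mass on $Y$.

Write $T=[Y]+dd^c\varphi$, with the normalization $dd^c\log|f|=[Y]$ for a local equation $f$. For $R>0$ put
$$T_R=[Y]+dd^c\max(\varphi,R).$$
Its local potential $\max(\varphi+\log|f|,\,R+\log|f|)$ is plurisubharmonic and dominates that of $T$. So $T_R$ is positive and has no mass on $Y$.

As $R\to\infty$, $T_R\to[Y]$ weakly. The supports shrink to $Y$, because $\varphi$ is bounded above outside any neighborhood of $Y$.

Let $U$ be a small tubular neighborhood of $Y$, and let $L$ be the flat extension of $N$ to $U$. For large $R$, the current $\Theta_R=T_R\wedge\omega^{m-2}$ has compact support in $U$. For a $1$-form $\xi$ with values in a flat bundle, put
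$$\|\xi\|_R^2=\int_{U\setminus Y}\Theta_R\wedge\big(i\,\xi^{1,0}\wedge\overline{\xi^{1,0}}+i\,\overline{\xi^{0,1}}\wedge\xi^{0,1}\big).$$

**An energy identity.** Suppose $u_1,\dots,u_{n-1}$ vanish. Then $Y$ is defined by local holomorphic sections $w_j$ of $L$ with $w_j-w_k=O(w_j^{n+1})$. The differences $w_j^{-n}-w_k^{-n}$ are holomorphic, and their restrictions to $Y$ represent a nonzero multiple of $u_n$.

After shrinking $U$, use a partition of unity to form $h=\sum\rho_jw_j^{-n}$. This is a smooth section of $L^{-n}$ on $U\setminus Y$, and $|h|\to\infty$ along $Y$. The form $\gamma=\bar\partial h$ is smooth on $U$, and $\gamma|_Y$ represents a nonzero multiple of $u_n$.

For $\chi\in C_c^\infty(\mathbb R)$, the form $\chi(|h|^2)\,i\,dh\wedge d\bar h$ is closed and vanishes near $Y$. It is therefore exact on $U$, so it pairs to zero with $\Theta_R$. Its $(1,1)$-part is
$$\chi(|h|^2)\big(i\,\partial h\wedge\overline{\partial h}-i\,\bar\gamma\wedge\gamma\big).$$
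Letting $\chi\geq0$ increase to $1$, we get
$$\|\partial h\|_R=\|\gamma\|_R=O(1)\qquad(R\to\infty).\tag{5.1}$$

**Vanishing of $u_n$.** The harmonic representative of $[\gamma|_Y]$ is $\bar\beta$, where $\beta$ is a closed holomorphic $1$-form on $Y$ with values in $L^n$. Pull $\beta$ back by a smooth retraction to a closed form $\tilde\beta$ on $U$.

Fix $\chi\in C_c^\infty(\mathbb R)$ equal to $1$ near $0$, and put $h_k=\chi(|h|^2/k)\,h$. This section is smooth on $U$, so $\int\Theta_R\wedge dh_k\wedge\tilde\beta=0$.

We have $dh_k=p_k\,dh+q_k\,d\bar h$, where $p_k,q_k$ are uniformly bounded, and $p_k\to1$, $q_k\to0$ pointwise off $Y$. By (5.1), $\|dh\|_R<\infty$. Dominated convergence therefore gives
$$\int_{U\setminus Y}\Theta_R\wedge dh\wedge\tilde\beta=0.$$
Since $\Theta_R$ has no mass on $Y$, the Cauchy–Schwarz inequality yields
$$\Big|\int_U\Theta_R\wedge\gamma\wedge\tilde\beta^{1,0}\Big|\le\|\partial h\|_R\,\|\tilde\beta^{0,1}\|_R .$$

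Let $R\to\infty$. The last factor tends to $0$, because $\tilde\beta^{0,1}$ pulls back to zero on $Y$. By (5.1) we obtain
$$0=\int_Y\gamma\wedge\beta\wedge\omega^{m-2}=\int_Y\bar\beta\wedge\beta\wedge\omega^{m-2}.$$
Hence $\beta=0$ and $u_n=0$. ∎

## 6. Higher codimension

### Proof of Theorem D

Let $s=(s_1,\dots,s_r)$ be the sections defining $Y$, and let $L$ be the flat extension of $\mathcal H|_Y$ to a neighborhood of $Y$. The normal bundle is $L|_Y^{\oplus r}$, so the obstruction classes lie in direct sums of the groups $H^1(Y,L^{-n})$, $n\geq1$. These vanish if $Y$ is a torus.

The case $r=1$ is Theorem A, so let $r\ge2$. By [K1, §3], infinite type gives formal sections $w^1,\dots,w^r$ of $L$ that vanish on $Y$ and satisfy $dw^\lambda=ds_\lambda$ along $Y$.

Take local coordinates $(z,x)$ with $x_\lambda=s_\lambda/e$, where $e$ is a local frame of $\mathcal H$ that restricts to a flat unit frame on $Y$. Then
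$$w^\lambda=x_\lambda+\sum_{k\ge2}w_k^\lambda(z,x),$$
where $w_k^\lambda$ is a homogeneous polynomial of degree $k$ in $x$.

For $p\in\mathbb C^r\setminus\{0\}$ let $X_p=\{s\in\mathbb Cp\}\subset X$. This is the fiber over $[p]$ of the morphism $\operatorname{Bl}_YX\to\mathbb P^{r-1}$. For $p$ in a dense open set $G\subset(\mathbb C^*)^r$, it is a compact Kähler manifold that contains $Y$ as a hypersurface.

For $p\in G$, each $w^\lambda/p_\lambda$ restricts to a formal linearization of $Y\subset X_p$. These restrictions converge by Theorem A. They have the same linear term, so they coincide by Lemma 2.3. Consequently
$$x_\mu w^\lambda=x_\lambda w^\mu.\tag{6.1}$$

Fix a closed polydisc $K$ in the $z$-chart. For $\ell\in\mathbb N$, the sets
$$\Big\{p\in G:\ \sup_{z\in K}|w_k^\lambda(z,p)|\le\ell^k\ \text{for all }k,\lambda\Big\}$$
are closed in $G$ and cover $G$. By Baire's theorem, one of them contains a closed ball, say with center $p_0$ and radius $\epsilon$.

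Now $w_k^\lambda(z,x)$ is the coefficient of $\zeta^k$ in $w_k^\lambda(z,p_0+\zeta x)$. Cauchy's inequality gives $|w_k^\lambda(z,x)|\le\ell^k$ for $z\in K$ and $|x|\le\epsilon$. So the series $w^\lambda$ converge for $|x|<\epsilon/\ell$, and $Y$ is flat.

By (6.1), $w^\lambda=u\,x_\lambda$ for a holomorphic unit $u$ independent of $\lambda$. Hence $s_\lambda/w^\lambda$ is a nowhere vanishing section of $\mathcal H\otimes L^{-1}$ near $Y$. So $\mathcal H$ is flat near $Y$, and it is semipositive by Lemma 2.1. ∎

### Proof of Corollary E

Let $\pi:X\to V$ be the blow-up, with total exceptional divisor $\Sigma$. Put $r=m-1$ and $\mathcal H=\pi^*A\otimes\mathcal O(-\Sigma)$, so that $K_X^{-1}=\mathcal H^r$.

The curve $E$ is connected by ampleness and has genus one by adjunction. Its strict transform $Y$ is the transversal intersection of $r$ members of $|\mathcal H|$, and $\deg\mathcal H|_Y=0$. If $\mathcal H|_Y$ has infinite order, Theorem D applies.

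Suppose it has finite order $\ell$. For $-r<k\le0$ we have $R\pi_*\mathcal O(-k\Sigma)=\mathcal O_V$. So $\mathcal H^k$ has no higher cohomology, by Kodaira vanishing on $V$.

We now induct on $k=1,\dots,\ell$. The Koszul resolution of $\mathcal I_Y\otimes\mathcal H^k$ involves only $\mathcal H^{k-1},\dots,\mathcal H^{k-r}$. So $\mathcal I_Y\otimes\mathcal H^k$ has no higher cohomology. If $k<\ell$, then $H^*(Y,\mathcal H^k)=0$, so $\mathcal H^k$ has no higher cohomology either.

For $k=\ell$ we conclude that a trivializing section of $\mathcal H^\ell|_Y$ extends to $X$. Its local $\ell$-th roots make $\mathcal H$ flat near $Y$. The equations of $Y$ in these frames show that $Y$ is flat. Lemma 2.1 gives semipositivity. ∎

### Proof of Proposition F

Filip and Tosatti [FT] constructed an elliptic curve $E$ in a rational surface $S$ with the following properties. Its normal bundle $N$ has degree zero and infinite order, and $E$ has no holomorphic tubular neighborhood.

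By [A, Theorem 4.2.1], the formal neighborhood of such a curve is isomorphic to that of the zero section of $N$. This gives a formal retraction $\hat\pi$ onto $E$ and a formal linearization $(L,w)$. By Theorem A, $w$ converges.

Fix a point $o\in\mathbb P^{r-2}$ with local coordinates $y$ centered there. Put
$$X=S\times E\times\mathbb P^{r-2},\qquad Y=\{(q,q,o):q\in E\}.$$
The difference $\hat\pi(p)-q$ lifts to a formal function $\hat F(p,q)$ with values in $\operatorname{Lie}E=\mathbb C$ that vanishes on $Y$. Then $(w,\hat F,y)$ is a formal defining system of $Y$ with constant diagonal unitary transitions. So $Y$ has normal bundle $N\oplus\mathcal O^{r-1}$ and is of infinite type.

Suppose $Y$ is flat. Then it is cut out transversally by a holomorphic section $v$ of a unitary flat vector bundle $\mathcal V$ near $Y$. Through the isomorphism $dv$, the conormal section $d\hat F$ corresponds to a holomorphic section of $\mathcal V^*|_Y$. This section is flat by [K1, Lemma 2.1], so it extends to a flat section near $Y$.

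Pairing it with $v$ gives a holomorphic function $F$ with $F|_Y=0$ and $dF=d\hat F$ along $Y$. Solving $F(p,q,o)=0$ for $q$ gives a holomorphic retraction $\pi$ of a neighborhood of $E$ in $S$ onto $E$.

Near $E$ we have $L\cong\pi^*N$ as flat bundles. So $(\pi,w)$ is a holomorphic map to the total space of $N$. It is the identity on $E$ and has invertible differential along $E$. It is therefore a holomorphic tubular neighborhood, which is a contradiction. ∎
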